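\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\sxc}{\mathrm{sxc}}
\newcommand{\xc}{\mathrm{xc}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{assum}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{exm}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Semidefinite Lifts of Random Polytopes and Smooth Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the size of the smallest semidefinite program that describes a polytope, or approximates a convex body, in a fixed dimension $d$. A count of parameters shows that a random polytope with $n$ vertices needs size of order at least $n^{1/4}$. The best published upper bound is $O(n^{1/2})$, and it comes from linear programs. We prove that the size is $n^{1/4+o(1)}$ for every $d\leq 17$, when the points are drawn from the boundary or the interior of any smooth body with positive curvature. In the same dimensions, the worst-case size needed to approximate such a body within Hausdorff distance $\epsilon$ is $\epsilon^{-(d-1)/8+o(1)}$.

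For $d\geq 18$ we obtain the upper bounds $n^{(d-5)/(3d-3)+o(1)}$ and $\epsilon^{-(d-5)/6-o(1)}$, and we do not know whether they are optimal. In every dimension our bounds are polynomially smaller than what linear programs can achieve. The main tool is a system of operator-norm and nuclear-norm constraints that reads one entry of an arbitrary table, with an error controlled by the uncertainty in each digit of the address.
\end{abstract}

\section{Introduction}

Lifted descriptions of convex sets are a basic tool of optimization. A set with a complicated boundary is often the projection of a much simpler set, and a linear objective can then be optimized over the simpler set. The lift is called \textit{linear} when that set is a polyhedron, and \textit{semidefinite} when it is defined by a linear matrix inequality. Its size is the number of inequalities in the first case and the order of the matrix in the second.

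Our goal is to find out how much a semidefinite lift can save for a set with no symmetry or algebraic structure. There are three reasons to ask this. First, the linear version of the question has a sharp answer for random polytopes. Kwan, Sauermann and Zhao (2022) showed that $n$ random points on a sphere of fixed dimension span a polytope whose smallest linear lift has size of order $\sqrt n$. For semidefinite lifts this leaves a gap between $\sqrt n$ and the lower bound $n^{1/4}$ that follows from the work of Gouveia, Robinson and Thomas (2015).

Second, convex bodies usually have to be approximated. Polytopes with $O(\epsilon^{-(d-1)/2})$ facets or vertices reach accuracy $\epsilon$ (Dudley 1974, Bronshteyn and Ivanov 1975). The approximating power of semidefinite descriptions is much less understood. It is discussed by Barvinok and Veomett (2008) and Barvinok (2012), and by Soh and Chandrasekaran (2021) in connection with fitting a set to its support function.

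Third, the answer measures the advantage of semidefinite over linear programming on typical sets. Separations such as that of Fawzi, Saunderson and Parrilo (2016) use highly symmetric polytopes of growing dimension.

Earlier work on the problem follows two lines. The first gives lower bounds by counting. A linear lift of size $m$ has about $m^2$ parameters and a semidefinite lift has about $m^4$; see Fiorini, Rothvo\ss{} and Tiwary (2012), Rothvo\ss{} (2013), Padrol (2016), Bri\"et, Dadush and Pokutta (2015) and Gouveia et al.\ (2015). The second constructs linear lifts in which distant parts of the boundary share the same variables; see Shitov (2014) and Kwan et al.\ (2022). By the first line of work, no construction of the second kind can go below $\sqrt n$ for a random polytope.

We construct lifts that use essentially all $m^4$ parameters. A vertex is addressed by the digits of its position, and its coordinates are written as sums of entries of tables. Each table is stored in a linear map between two spaces of matrices. The reading is exact at a vertex. At other points of the lift it has an error, which is small unless the point behaves like a mixture of distant vertices. Such a mixture lies well inside the body, and curvature leaves room for the error. The principle that the slack between distant parts of the boundary can absorb such errors is taken from Kwan et al.\ (2022), which is the work closest to ours.

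The general theory of lifts goes back to Yannakakis (1991), and it was extended to cones by Gouveia, Parrilo and Thomas (2013). Small lifts of regular polygons appear in Ben-Tal and Nemirovski (2001), and a recent variant of the problem for polygons is solved by Black et al.\ (2026). Fawzi et al.\ (2015) survey the semidefinite case.

Section \ref{s:high} summarizes the results, and Section \ref{s:setup} gives the definitions and assumptions. Section \ref{s:table} constructs the program that reads a table. Section \ref{s:lift} uses it to lift polytopes. Sections \ref{s:random} and \ref{s:approx} treat random polytopes and approximation, and Section \ref{s:concl} concludes. The appendix contains the proofs.

\section{Highlights of the Results}\label{s:high}

All the upper bounds involve the exponent
\begin{equation}\label{e:kappa}
\kappa=\kappa_d=\max\left\{\frac14,\ \frac{d-5}{3(d-1)}\right\}.
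\end{equation}
It equals $1/4$ for $d\leq17$, and it is less than $1/3$ for every $d$.

\subsubsection*{Exact lifts of polytopes}

A polytope whose $n$ vertices are spread roughly evenly near the boundary of a smooth, positively curved body has an exact semidefinite lift of size $n^{\kappa+o(1)}$. The positions of the vertices are otherwise arbitrary. For random polytopes in dimension $d\leq 17$ this matches the lower bound, so the smallest size is $n^{1/4+o(1)}$.

\subsubsection*{Approximation of convex bodies}

Every smooth, positively curved body is within distance $\epsilon$ of a polytope that has a semidefinite lift of size $\epsilon^{-(d-1)\kappa/2-o(1)}$. For $d\leq17$ the exponent is $(d-1)/8$ and is optimal. Linear lifts need an exponent of at least $(d-1)/4$.

\subsubsection*{Reading a table}

The construction rests on a statement with no geometry in it, Theorem \ref{t:table}. Roughly, matrices of order $m$ can store $m^3u$ arbitrary numbers, for any $1\leq u\leq m$, if uncertainty in the address may be amplified by a factor $\sqrt u$.

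\subsubsection*{The remaining gap}

For $d\geq18$ we place the exponent for random polytopes between $1/4$ and $\kappa_d$, but we do not determine it.

\section{General Setup}\label{s:setup}

\subsection{Lifts and their size}

A convex set has a \textit{semidefinite description of size $m$} if it is a linear image of the solution set of finitely many linear equations and linear matrix inequalities whose orders add up to $m$. A scalar inequality has order one. We write $\sxc(C)$ for the least such $m$, and $\xc(C)$ for the least $m$ when all the inequalities are scalar.

For a convex body $C$, a description of size $m$ is equivalent to a representation $C=\pi(\mathcal S^m_+\cap\mathcal L)$. Here $\mathcal S^m_+$ is the cone of real positive semidefinite matrices of order $m$, $\mathcal L$ is an affine subspace and $\pi$ is linear. Thus $\sxc(C)$ is the usual positive semidefinite rank. Linear images and affine sections do not increase the size, and sizes add under Minkowski sums.

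For square matrices we write $\ip XY=\tr(X^TY)$, and $\|\cdot\|_{\op}$ and $\|\cdot\|_*$ for the operator and nuclear norms. Recall that $|\ip XY|\leq\|X\|_*\|Y\|_{\op}$. The constraints $\|Y\|_{\op}\leq s$ and $\|X\|_*\leq s$ are equivalent, respectively, to
$$
\begin{pmatrix}sI&Y\\Y^T&sI\end{pmatrix}\succeq0
\qquad\text{and}\qquad
\begin{pmatrix}W_1&X\\X^T&W_2\end{pmatrix}\succeq0,\quad \tr W_1+\tr W_2=2s,
$$
where $W_1,W_2$ are auxiliary variables. For matrices of order $m$, each constraint has size $2m$.

\subsection{The bodies and the polytopes}

We fix $d\geq2$ and $\Lambda\geq2$, and put $D=d-1$. The support function of a compact convex set is $h_K(\nu)=\max_{v\in K}\nu^Tv$. The Hausdorff distance is $d_H(K,K')=\sup_{|\nu|=1}|h_K(\nu)-h_{K'}(\nu)|$.

\begin{assum}\label{a:body}
$K\subset\R^d$ is a convex body with a $C^2$ boundary, and all its principal curvatures lie in $[1/\Lambda,\Lambda]$.
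\end{assum}

By Blaschke's rolling theorem (Schneider 2014), each boundary point of $K$ lies on the boundary of a ball of radius $1/\Lambda$ contained in $K$, and of a ball of radius $\Lambda$ containing $K$. We may therefore choose the origin so that $\Lambda^{-1}\mathbb B\subset K\subset2\Lambda\mathbb B$, where $\mathbb B$ is the unit ball.

The next assumption involves a spacing $\delta>0$ and a small exponent $\gamma>0$.

\begin{assum}\label{a:poly}
$P\subset K$ is a polytope such that:\\
(i) $d_H(P,K)\leq\delta^{2-\gamma}$;\\
(ii) every ball of radius $\delta$ contains at most $\delta^{-\gamma}$ vertices of $P$.
\end{assum}

The following examples are used throughout the paper.

\begin{exm}[Random points on the boundary]\label{x:bd}
$P$ is the convex hull of $n$ independent points of $\partial K$. Their common density with respect to normalized surface measure lies in $[1/\Lambda,\Lambda]$. Here $\delta=n^{-1/D}$.
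\end{exm}

\begin{exm}[Random points in the body]\label{x:in}
$P$ is the convex hull of $N$ independent uniform points of $K$. We put $n=N^{D/(d+1)}$, which is the order of the number of vertices, and again $\delta=n^{-1/D}$.
\end{exm}

\begin{exm}[Nets]\label{x:net}
$P$ is the convex hull of a maximal $\delta$-separated subset of $\partial K$.
\end{exm}

\section{Reading a Table with a Semidefinite Program}\label{s:table}

A \textit{table} is a function $T:\A^k\to\R$, where $\A$ is a finite alphabet. A convex program cannot hold a single address $a=(a_1,\ldots,a_k)$, because its feasible set also contains mixtures. We let it hold one measure $p_j$ on $\A$ for each digit. Write $\mathbf 1_c$ for the unit mass at $c\in\A$.

\begin{thm}\label{t:table}
Let $1\leq u\leq q$ and $k\geq1$ be integers. Suppose $|\A|\leq q^3u$ and $|T|\leq\tau$, and put $w=\{2u\log(8q^{5k})\}^{1/2}$. There is a convex cone $\mathcal C(T)$ of points $(\mu,p_1,\ldots,p_k,t)$, with a semidefinite description of size at most $4k|\A|q^k$, such that:
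\begin{itemize}
\item[(i)] at every point of $\mathcal C(T)$, each $p_j$ is a nonnegative measure on $\A$ of total mass $\mu$;
\item[(ii)] $(1,\mathbf 1_{a_1},\ldots,\mathbf 1_{a_k},T(a))\in\mathcal C(T)$ for every $a\in\A^k$;
\item[(iii)] at every point of $\mathcal C(T)$ and for every $y\in\A^k$,
$$
|t-\mu T(y)|\leq4\tau\sum_{j=1}^kw^{j-1}\{\mu-p_j(y_j)\}.
$$
\end{itemize}
\end{thm}

When $u=q$, the table can have $q^{4k}$ entries, while the size is $q^{k+O(1)}$ for fixed $k$. The weights in (iii) are unequal: uncertainty in an early digit costs much less than uncertainty in a late one. In the application, the early digits describe the fine position of a vertex and the late digits its coarse position.

\begin{remark}
Splitting an address in order to share the work of evaluating an arbitrary function is an idea of Lupanov (1958). Storing many numbers in a small matrix, at the price of a weak signal for each of them, is familiar from quantum random access codes (Ambainis et al.\ 2002). Here the reading must also be exact at every true address and controlled at every other feasible point. We obtain both properties from two chains of norm constraints that remove one digit at a time.
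\end{remark}

\section{Lifts of Polytopes}\label{s:lift}

\subsection{A local construction}

Fix an integer $J\geq3$ and put $\theta=1/(8DJ)$. For a large integer $M$, let $L=M^J$ and $\A=\{0,\ldots,M-1\}^D$. Every $x\in[0,L)^D$ has a unique expansion
$$
x=\sum_{j=0}^{J-1}z_jM^j+o,\qquad z_j\in\A,\quad o\in[0,1)^D.
$$
A digit $z_j$ is \textit{central} if all its coordinates lie in $[\theta M,(1-\theta)M-1]$. A point is central if all its digits are. A central point stays away from the boundary of its cell at every scale.

\begin{thm}\label{t:local}
Let $0<\lambda\leq1$. There are constants $M_0$ and $C$, depending only on $(D,J,\lambda)$, for which the following holds when $M\geq M_0$. Suppose that on $[0,L]^D$ the function $f$ is $C^2$, the function $g$ is convex, and
$$
\lambda I\preceq\nabla^2f\preceq\lambda^{-1}I,\qquad f\leq g\leq f+M.
$$
Let $\mathcal X$ be a set of central points with at most $M$ points in each cell $z+[0,1)^D$, $z\in\Z^D$. Then there is a convex cone $Q\subset\R\times\R^D\times\R$, with a semidefinite description of size at most $CM^{4D}L^{D\kappa}$, such that:
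\begin{itemize}
\item[(i)] $(1,x,g(x))\in Q$ for every $x\in\mathcal X$;
\item[(ii)] every nonzero point of $Q$ is a positive multiple of some $(1,x,t)$ with $x\in[0,L]^D$ and $t\geq g(x)$.
\end{itemize}
\end{thm}

Part (ii) has no error term, which is why the resulting lifts are exact.

\subsection{The main theorem}

We apply Theorem \ref{t:local} to the gauge functions of $K$ and $P$, restricted to the faces of a cube.

\begin{thm}\label{t:main}
For every $\eta>0$ there are $\gamma>0$ and $\delta_0>0$, depending only on $(d,\Lambda,\eta)$, such that under Assumptions \ref{a:body} and \ref{a:poly} with $\delta<\delta_0$,
$$
\sxc(P)\leq\delta^{-(d-1)\kappa-\eta}.
$$
\end{thm}

\begin{remark}\label{r:17}
The dimension $17$ arises as follows. Moving from one digit to the next multiplies distances by $M$, so it multiplies the slack supplied by curvature by $M^2$. It multiplies the error in Theorem \ref{t:table} by about $\sqrt u$. We can therefore afford $u\leq M^4$. The most economical choice is $u=q=M^{D/4}$, and it is affordable exactly when $D\leq16$. For larger $D$ we take $u=M^4$ and $q=M^{(D-4)/3}$.
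\end{remark}

\section{Random Polytopes}\label{s:random}

\begin{thm}\label{t:random}
Let Assumption \ref{a:body} hold, and let $P$ and $n$ be as in Example \ref{x:bd} or Example \ref{x:in}. For every $\eta>0$, with probability tending to one as $n\to\infty$,
$$
n^{1/4-\eta}\leq\sxc(P)\leq n^{\kappa+\eta}\qquad\text{and}\qquad\xc(P)\geq n^{1/2-\eta}.
$$
In particular, if $2\leq d\leq17$, then $\log\sxc(P)/\log n\to1/4$ in probability.
\end{thm}

\begin{remark}
The new statement is the upper bound. The lower bounds follow from the arguments of Fiorini et al.\ (2012) and Gouveia et al.\ (2015). When $K$ is a ball and the distributions are uniform, the two examples are the models for which Kwan et al.\ (2022) proved that $\xc(P)$ has order $\sqrt n$. For these models and $d\leq17$, we obtain $\xc(P)=\sxc(P)^{2+o(1)}$. In every fixed dimension, $\xc(P)\geq\sxc(P)^{3/2}$ with probability tending to one, because $\kappa<1/3$.
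\end{remark}

\section{Approximation of Convex Bodies}\label{s:approx}

Let $\mathcal K$ be the class of bodies that satisfy Assumption \ref{a:body}. The worst-case size at accuracy $\epsilon$ is
$$
m_{\rm sdp}(\epsilon)=\sup_{K\in\mathcal K}\min\{\sxc(K'):K'\text{ is a convex body and }d_H(K',K)\leq\epsilon\}.
$$
We define $m_{\rm lp}(\epsilon)$ in the same way with $\xc$.

\begin{thm}\label{t:approx}
There is $c>0$ such that, for every $\eta>0$ and all sufficiently small $\epsilon$,
$$
\frac{c\,\epsilon^{-(d-1)/8}}{\{\log(1/\epsilon)\}^{1/4}}\leq m_{\rm sdp}(\epsilon)\leq\epsilon^{-\max\{(d-1)/8,\ (d-5)/6\}-\eta},
\qquad
m_{\rm lp}(\epsilon)\geq\frac{c\,\epsilon^{-(d-1)/4}}{\{\log(1/\epsilon)\}^{1/2}}.
$$
In particular, $m_{\rm sdp}(\epsilon)=\epsilon^{-(d-1)/8+o(1)}$ for $2\leq d\leq17$.
\end{thm}

\begin{remark}
The upper bound is attained by the polytopes of Example \ref{x:net}, whereas the lower bound allows arbitrary convex bodies as approximants. For $d\leq17$, therefore, curved approximants do not improve the worst-case exponent.
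\end{remark}

\section{Conclusion}\label{s:concl}

In dimensions up to $17$, the count of parameters gives the correct exponent for semidefinite lifts of random polytopes and for semidefinite approximation of positively curved bodies. In every fixed dimension, semidefinite lifts are polynomially smaller than linear lifts for both problems.

Two questions are not settled here. The first is whether the change of exponent at $d=18$ is real. Proving that it is would require a lower bound stronger than a count of parameters. The second is whether the curvature assumption can be removed. Our construction uses it to pay for every error, so it does not apply to bodies with flat pieces or corners.

\appendix
\section*{Appendix}

\section{Proof of Theorem \ref{t:table}}

By scaling $t$ we may assume $\tau=1$. We use the following inequality (Tropp 2012, Theorem 1.5). Let $B_c$ be fixed square matrices of order $m$ with $\sum_cB_cB_c^T\preceq vI$ and $\sum_cB_c^TB_c\preceq vI$, and let $s(c)$ be independent uniform signs. Then, for $x>0$,
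\begin{equation}\label{e:tropp}
\Pr\Big(\Big\|\sum_cs(c)B_c\Big\|_{\op}\geq x\Big)\leq2m\exp\{-x^2/(2v)\}.
\end{equation}

\subsection*{Step 1: encoding the symbols}

Since $|\A|\leq q^3u$, we can identify $\A$ with a set of pairs $c=(\alpha(c),\beta(c))$, where $\alpha=(\alpha',\alpha'')$ and $\beta=(\beta',\beta'')$ belong to $\Z_q^2$ and
$$
\alpha'-\alpha''-\beta'+\beta''\in\{0,\ldots,u-1\}\pmod q.
$$
Let $E_\alpha$ be the $q\times q$ matrix with a one in position $(\alpha',\alpha'')$ and zeros elsewhere. Once three of the four coordinates of a symbol are fixed, the fourth has at most $u$ possible values. Hence, for every $\alpha$,
\begin{equation}\label{e:rows}
\sum_{c:\,\alpha(c)=\alpha}E_{\beta(c)}E_{\beta(c)}^T\preceq uI,\qquad
\sum_{c:\,\alpha(c)=\alpha}E_{\beta(c)}^TE_{\beta(c)}\preceq uI.
\end{equation}
The same holds with the roles of $\alpha$ and $\beta$ exchanged.

Given signs $s_j:\A\to\{-1,1\}$, to be chosen in Step 2, put
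$$
U_{j,c}=s_j(c)E_{\alpha(c)},\qquad V_c=E_{\beta(c)}.
$$
For $a\in\A^k$, let $\mathbf U_a=U_{1,a_1}\otimes\cdots\otimes U_{k,a_k}$ and $\mathbf V_a=V_{a_1}\otimes\cdots\otimes V_{a_k}$. The table is stored in the linear map
$$
\Phi(X)=\sum_{a\in\A^k}T(a)\ip{\mathbf U_a}{X}\mathbf V_a.
$$
A symbol is determined by the pair $(\alpha,\beta)$, so
\begin{equation}\label{e:diag}
\ip{\Phi(\mathbf U_a)}{\mathbf V_a}=T(a)\qquad\text{for all }a\in\A^k.
\end{equation}
For a matrix $Y$ of order $q^j$ and a matrix $V$ of order $q$, let $Y[V]$ be the contraction of the last tensor factor. It is the matrix of order $q^{j-1}$ defined by $\ip{Y[V]}{X}=\ip{Y}{X\otimes V}$ for all $X$.

\subsection*{Step 2: choosing the signs}

For $0\leq j\leq k$, $\alpha_1,\ldots,\alpha_j\in\Z_q^2$ and $b\in\A^{k-j}$, define matrices of order $q^j$ by $R_0(b)=T(b)$ and
\begin{equation}\label{e:rec}
R_j(\alpha_1,\ldots,\alpha_j;b)=\sum_{c:\,\alpha(c)=\alpha_j}s_j(c)\,R_{j-1}(\alpha_1,\ldots,\alpha_{j-1};c,b)\otimes E_{\beta(c)}.
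\end{equation}
Define $R_j'(\beta_1,\ldots,\beta_j;b)$ in the same way, with $\alpha$ and $\beta$ exchanged. Let $\mathcal R_j$ consist of zero and all the matrices $\pm R_j$, and define $\mathcal R_j'$ similarly.

From the definition of $\Phi$, we have $\Phi(\mathbf U_a)\in\mathcal R_k$ and $\Phi^*(\mathbf V_a)\in\mathcal R_k'$, where $\Phi^*$ is the adjoint. Contracting (\ref{e:rec}) with any $V_c$ leaves at most one term of the sum. The same is true for $R_j'$ and $U_{j,c}$. Therefore
\begin{equation}\label{e:closed}
Y\in\mathcal R_j\ \Rightarrow\ Y[V_c]\in\mathcal R_{j-1},\qquad
Y\in\mathcal R_j'\ \Rightarrow\ Y[U_{j,c}]\in\mathcal R_{j-1}'.
\end{equation}

We claim that the signs can be chosen so that
\begin{equation}\label{e:norm}
\|Y\|_{\op}\leq w^j\qquad\text{for all }Y\in\mathcal R_j\cup\mathcal R_j',\quad0\leq j\leq k.
\end{equation}
This holds for $j=0$. Suppose $s_1,\ldots,s_{j-1}$ have been fixed so that it holds for $j-1$, and choose $s_j$ at random. By (\ref{e:rows}), inequality (\ref{e:tropp}) applies to each $R_j$ and $R_j'$ with $v=uw^{2(j-1)}$. There are at most $2q^{4k}$ such matrices. The probability that one of them has norm greater than $w^j$ is thus at most
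$$
2q^{4k}\cdot2q^k\exp\{-w^2/(2u)\}=1/2.
$$
So a suitable $s_j$ exists, and the claim follows by induction.

\subsection*{Step 3: the constraints}

Introduce matrix variables $X_j,Y_j$ of order $q^j$ for $0\leq j\leq k$, and $X_{j,c}$ of order $q^{j-1}$ for $1\leq j\leq k$ and $c\in\A$. The cone $\mathcal C(T)$ is defined by
$$
X_0=\mu,\qquad Y_k=\Phi(X_k),\qquad Y_0=t,
$$
together with the following constraints for all $1\leq j\leq k$ and $c\in\A$:
\begin{gather}
\sum_{c'}p_j(c')=\mu,\qquad X_j=\sum_{c'}X_{j,c'}\otimes U_{j,c'},\qquad X_{j-1}=\sum_{c'}X_{j,c'},\label{e:c1}\\
\|X_{j,c}\|_*\leq p_j(c),\qquad\|Y_j[V_c]-Y_{j-1}\|_{\op}\leq2w^{j-1}\{\mu-p_j(c)\}.\label{e:c2}
\end{gather}
There are $2k|\A|$ norm constraints, each of size at most $2q^k$. This gives the stated size. Part (i) is immediate.

For part (ii), take $X_j=U_{1,a_1}\otimes\cdots\otimes U_{j,a_j}$, which has nuclear norm one. Let $X_{j,c}$ equal $X_{j-1}$ for $c=a_j$ and zero otherwise. Put $Y_k=\Phi(\mathbf U_a)$ and $Y_{j-1}=Y_j[V_{a_j}]$. The operator-norm constraint is trivial for $c=a_j$. For $c\neq a_j$ it follows from (\ref{e:closed}) and (\ref{e:norm}). Finally, $Y_0=T(a)$ by (\ref{e:diag}).

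For part (iii), fix a feasible point and $y\in\A^k$. Write $\Delta_j=2w^{j-1}\{\mu-p_j(y_j)\}$ and $G_j=V_{y_1}\otimes\cdots\otimes V_{y_j}$, with $G_0=1$. Since $\|G_{j-1}\|_*=1$, the second constraint in (\ref{e:c2}) gives
\begin{equation}\label{e:ch1}
|\ip{Y_j}{G_j}-\ip{Y_{j-1}}{G_{j-1}}|=|\ip{Y_j[V_{y_j}]-Y_{j-1}}{G_{j-1}}|\leq\Delta_j.
\end{equation}
Next put $H_k=\Phi^*(\mathbf V_y)$ and $H_{j-1}=H_j[U_{j,y_j}]$. Then $H_j\in\mathcal R_j'$, and $H_0=T(y)$ by (\ref{e:diag}). By (\ref{e:c1}), (\ref{e:closed}), (\ref{e:norm}) and the first constraint in (\ref{e:c2}),
\begin{equation}\label{e:ch2}
|\ip{X_j}{H_j}-\ip{X_{j-1}}{H_{j-1}}|=\Big|\sum_{c\neq y_j}\ip{X_{j,c}}{H_j[U_{j,c}]-H_{j-1}}\Big|\leq\Delta_j.
\end{equation}
The two chains agree at $j=k$, because $\ip{Y_k}{G_k}=\ip{\Phi(X_k)}{\mathbf V_y}=\ip{X_k}{H_k}$. At $j=0$ their values are $t$ and $\mu T(y)$. Summing (\ref{e:ch1}) and (\ref{e:ch2}) over $j$ proves (iii). \hfill$\square$

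\section{Proofs for Section \ref{s:lift}}

\subsection{Proof of Theorem \ref{t:local}}

In this proof $C$ denotes constants that depend only on $(D,J,\lambda)$. Subtracting the same affine function from $f$ and $g$ changes $Q$ by a linear map. We may therefore assume $f(0)=0$ and $\nabla f(0)=0$. Put
$$
q=\lceil M^{D\kappa}\rceil,\qquad u=\min\{q,M^4\}.
$$
By (\ref{e:kappa}), $q^4\geq M^D$ and $q^3M^4\geq M^D$, so $|\A|\leq q^3u$. For tables with at most $J$ digits, the constant of Theorem \ref{t:table} satisfies $w\leq CM^2(\log M)^{1/2}$.

\subsubsection*{Step 1: the tables}

We identify an integer point $z\in[0,L)^D$ with its digits $(z_0,\ldots,z_{J-1})$, and write $z_{\geq k}=(z_k,\ldots,z_{J-1})$. For every such $z$, central or not, list the points of $\mathcal X$ in $z+[0,1)^D$ as $z+o(z,i)$, $1\leq i\leq M$. If there are fewer than $M$ points, complete the list with $o(z,i)=0$. Define
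$$
F(z,o)=f(z)+\nabla f(z)^To,\qquad r(z,i)=g(z+o(z,i))-F(z,o(z,i)).
$$
Then $0\leq r\leq M+D/(2\lambda)\leq2M$ for large $M$.

We add one more digit $z_{-1}=(i,O)\in\{1,\ldots,M\}\times\{0,1\}^D$. Put $e_{-1}=O$ and $e_\ell=z_\ell M^\ell$ for $\ell\geq0$, so that $|e_\ell|\leq\sqrt D\,M^{\ell+1}$ for all $\ell\geq-1$. For $0\leq j\leq J$, let $z^{[j]}=\sum_{\ell=j}^{J-1}e_\ell$. Thus $z^{[0]}=z$ and $z^{[J]}=0$. For $0\leq j<J$, define
\begin{align*}
T_{jj}&=f(z^{[j]})-f(z^{[j+1]})-\nabla f(z^{[j+1]})^Te_j,\\
T_{j\ell}&=\{\nabla f(z^{[j]})-\nabla f(z^{[j+1]})\}^Te_\ell,\qquad-1\leq\ell<j.
\end{align*}
Telescoping first $f$ and then $\nabla f$ gives
\begin{equation}\label{e:tele}
F(z,O)=\sum_{j=0}^{J-1}\sum_{\ell=-1}^jT_{j\ell}.
\end{equation}

For $-1\leq\ell<J$, the \textit{window} $W_\ell$ is the triple $(z_\ell,z_{\ell+1},z_{\ell+2})$, with indices above $J-1$ omitted. The term $T_{j\ell}$ depends only on $z_\ell$ and $z_{\geq j}$. It is therefore a function of $W_\ell$ and $z_{\geq k}$, where $k=\max\{j,\ell+3\}\geq2$. The Hessian bound gives
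\begin{equation}\label{e:amp}
|T_{j\ell}|\leq CM^{j+\ell+2}\leq CM^{2k-1}.
\end{equation}
The functions $o$ and $r$ depend on $W_*=(i,z_0,z_1)$, which is a part of $W_{-1}$, and on $z_{\geq2}$.

\subsubsection*{Step 2: the cone}

For each window, introduce as variables a nonnegative measure on its values. Require that consecutive measures have the same marginal on their common digits. Require also that the digits $z_0,\ldots,z_{J-1}$ have mass only on central values. All the measures then have the same total mass $\mu$.

If $\mu=1$, these measures are the marginals of a joint distribution of $(z_{-1},\ldots,z_{J-1})$. Indeed, draw $W_{-1}$, and then draw each further digit from its conditional law given the previous two. We write $\Pr$ and $E$ for this distribution, and extend the notation homogeneously to other values of $\mu$.

Let $W$ be a window or $W_*$, and let $T(W,z_{\geq k})$ be a real function. To \textit{read} $T$ means to introduce, for each value $\omega$ of $W$, a point
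$$
(\mu_\omega,p_{\omega,k},\ldots,p_{\omega,J-1},t_\omega)\in\mathcal C(T(\omega,\cdot)),
$$
subject to the linear equations
$$
\mu_\omega=\Pr(W=\omega),\qquad\sum_\omega p_{\omega,j}(c)=\Pr(z_j=c)\quad(k\leq j<J,\ c\in\A).
$$
If $k\geq J$, we simply put $\mu_\omega=\Pr(W=\omega)$ and $t_\omega=\mu_\omega T(\omega)$. We denote the outputs by $t_\omega(T)$, and their sum by $t(T)$.

We read all the $T_{j\ell}$, the function $r$, and the $D$ coordinates of $o$. We then impose the linear equations
\begin{equation}\label{e:offset}
E[O\,1\{W_*=\omega\}]=t_\omega(o)\qquad\text{for every }\omega.
\end{equation}
The cone $Q$ consists of the resulting points $(\mu,\bar x,t)$, where
$$
\bar x=\sum_{\ell=-1}^{J-1}E\,e_\ell=E(z+O),\qquad t=\sum_{j,\ell}t(T_{j\ell})+t(r).
$$
A window has at most $2^DM^{3D}$ values, and at most $C$ functions are read. By Theorem \ref{t:table}, the total size is at most $CM^{4D}q^J\leq CM^{4D}L^{D\kappa}$.

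To prove (i), let $x=z+o(z,i)\in\mathcal X$. Make $z$ and $i$ deterministic, and give $O$ any distribution with mean $o(z,i)$. By Theorem \ref{t:table}(ii), every function can be read with $t_\omega(T)=\mu_\omega T(\omega,z_{\geq k})$. Then (\ref{e:offset}) holds and $\bar x=x$. Since $F$ is affine in its second argument, (\ref{e:tele}) gives $t=F(z,o(z,i))+r(z,i)=g(x)$.

\subsubsection*{Step 3: a reference address}

We turn to (ii). If $\mu=0$, then $\bar x=0$, and $t=0$ by Theorem \ref{t:table}(iii). So we may take a feasible point with $\mu=1$.

Since $z$ is central, every $x\in z+[0,1]^D$ satisfies
\begin{equation}\label{e:central}
x-z^{[j]}\in[\theta M^j,(1-\theta)M^j]^D,\qquad1\leq j\leq J.
\end{equation}
Taking $j=J$ shows that $\bar x\in[\theta L,(1-\theta)L]^D$. Let $a$ be an affine function with $a\leq g$ and $a(\bar x)=g(\bar x)$. We must show that $t\geq a(\bar x)$.

Put $\sigma=f-a$, and let $y$ minimize $\sigma$ over $[0,L]^D$. We have $\sigma\geq f-g\geq-M$, so strong convexity gives
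\begin{equation}\label{e:growth}
\sigma(x)\geq-M+\tfrac\lambda2|x-y|^2,\qquad x\in[0,L]^D.
\end{equation}
Since $\sigma(\bar x)\leq0$, it follows that $|\bar x-y|\leq(2M/\lambda)^{1/2}<\theta L$ for large $M$. Hence $y$ is an interior point and $\nabla\sigma(y)=0$. Let $y_0,\ldots,y_{J-1}$ be its digits, and define
$$
\Pi=\sum_{j=2}^{J-1}M^{2j}\Pr(z_j\neq y_j),\qquad\rho=M^{-1}(\log M)^{J/2}.
$$
We show that the errors of reading are at most $C\rho\Pi$, while the slack is at least a constant times $\Pi$.

\subsubsection*{Step 4: the errors}

Suppose $T(W,z_{\geq k})$ has been read, with $k\geq2$ and $|T|\leq\tau$. Apply Theorem \ref{t:table}(iii) and sum over $\omega$:
\begin{equation}\label{e:read}
\sum_\omega|t_\omega(T)-\mu_\omega T(\omega,y_{\geq k})|\leq4\tau\sum_{j\geq k}w^{j-k}\Pr(z_j\neq y_j)\leq C\tau M^{1-2k}\rho\Pi.
\end{equation}
Moreover,
$$
|ET(W,y_{\geq k})-ET(W,z_{\geq k})|\leq2\tau\Pr(z_{\geq k}\neq y_{\geq k})\leq2\tau M^{-2k}\Pi.
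$$
Combining these bounds with (\ref{e:tele}) and (\ref{e:amp}) yields
\begin{equation}\label{e:err1}
\Big|\sum_{j,\ell}t(T_{j\ell})-EF(z,O)\Big|\leq C\rho\Pi.
\end{equation}

Let $z'$ be the integer point with digits $(z_0,z_1,y_2,\ldots,y_{J-1})$. Put $o'=o(z',i)$ and $r'=r(z',i)$. All three are functions of $W_*$. Applying (\ref{e:read}) to $r$, with $k=2$ and $\tau=2M$, gives
\begin{equation}\label{e:err2}
|t(r)-Er'|\leq C\rho\Pi.
\end{equation}
Applying it to the coordinates of $o$, with $k=2$ and $\tau=1$, and using (\ref{e:offset}), gives
$$
\sum_\omega\big|E[(O-o')1\{W_*=\omega\}]\big|\leq CM^{-3}\rho\Pi.
$$
The vector $\nabla\sigma(z')$ is a function of $W_*$, and $|\nabla\sigma(z')|\leq\lambda^{-1}|z'-y|\leq CM^2$. H\"older's inequality then gives
\begin{equation}\label{e:err3}
|E\,\nabla\sigma(z')^T(O-o')|\leq C\rho\Pi.
\end{equation}

If $z\neq z'$, let $j^*\geq2$ be the largest index with $z_{j^*}\neq y_{j^*}$. Then $|z-z'|\leq CM^{j^*+1}\leq CM^{2j^*-1}$, so that $E|z-z'|\leq C\Pi/M$. Since $\nabla\sigma$ is Lipschitz and $|O-o'|\leq\sqrt D$, inequality (\ref{e:err3}) remains true with $\nabla\sigma(z)$ in place of $\nabla\sigma(z')$.

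Define
$$
S=F(z,o')+r'-a(z+o').
$$
The map $o\mapsto F(z,o)-a(z+o)$ is affine with gradient $\nabla\sigma(z)$, and $a(\bar x)=Ea(z+O)$. Hence (\ref{e:err1}), (\ref{e:err2}) and the last bound imply
\begin{equation}\label{e:total}
t-a(\bar x)\geq ES-C\rho\Pi.
\end{equation}

\subsubsection*{Step 5: the slack}

If $z=z'$, the definition of $r$ gives $S=(g-a)(z+o')\geq0$.

If $z\neq z'$, then $y\notin z^{[j^*]}+[0,M^{j^*})^D$. By (\ref{e:central}), $|z+o'-y|\geq\theta M^{j^*}$. Now use $r'\geq0$, the bound $F(z,o')\geq f(z+o')-D/(2\lambda)$, and (\ref{e:growth}). Since $j^*\geq2$, we obtain for large $M$
$$
S\geq\frac{\lambda\theta^2}2M^{2j^*}-M-\frac D{2\lambda}\geq\frac{\lambda\theta^2}4M^{2j^*}\geq\frac{\lambda\theta^2}8\sum_{j=2}^{J-1}M^{2j}1\{z_j\neq y_j\}.
$$
Thus $ES\geq\lambda\theta^2\Pi/8$. As $M\to\infty$ we have $\rho\to0$, so (\ref{e:total}) gives $t\geq a(\bar x)=g(\bar x)$ for $M\geq M_0$. \hfill$\square$

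\subsection{Proof of Theorem \ref{t:main}}

Fix an integer $J\geq\max\{3,5D/\eta\}$, and put $\gamma=1/(2J)$, $M=\lceil\delta^{-1/J}\rceil$ and $L=M^J$. For small $\delta$ we have $1\leq L\delta\leq2$ and $\delta^{-\gamma}\leq M^{1/2}$. Constants below depend only on $(d,\Lambda,J)$.

Since $h_K\geq1/\Lambda$, Assumption \ref{a:poly}(i) gives $(1-\Lambda\delta^{2-\gamma})K\subset P\subset K$. The gauge functions of the two bodies therefore satisfy
\begin{equation}\label{e:gauge}
\|\cdot\|_K\leq\|\cdot\|_P\leq(1+2\Lambda\delta^{2-\gamma})\|\cdot\|_K.
\end{equation}
The cone $\widehat P=\{(v,s):s\geq\|v\|_P\}$ is generated by the points $(v,1)$, where $v$ ranges over the vertices of $P$. Its section at $s=1$ is $P$. It is enough to find convex subcones of $\widehat P$ that together contain these generators and have total size at most $\delta^{-D\kappa-\eta}$. Their Minkowski sum is then $\widehat P$.

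Divide the vertices into $2d$ classes according to the index and the sign of a coordinate of largest absolute value. The classes are treated in the same way, so we consider those with $v_d=\max_i|v_i|$. On $[-2L,2L]^D$ define
$$
f(x)=L^2\|(x/L,1)\|_K,\qquad g(x)=L^2\|(x/L,1)\|_P.
$$
By (\ref{e:gauge}), $0\leq g-f\leq CM^{1/2}\leq M$.

To bound $\nabla^2f$, let $b=(x/L,1)$ and $v=b/\|b\|_K$. Let $\nu$ be the outer unit normal and $\mathrm{II}$ the second fundamental form of $\partial K$ at $v$. The Hessian of the gauge at $b$ is the quadratic form
$$
\xi\ \mapsto\ \frac{\mathrm{II}(\bar\xi,\bar\xi)}{\|b\|_K\,\nu^Tv},\qquad\bar\xi=\xi-\frac{\nu^T\xi}{\nu^Tv}\,v.
$$
Both $\|b\|_K$ and $\nu^Tv$ lie between positive constants. When $\xi_d=0$, the angle between $\xi$ and the line through $v$ is bounded below, so $|\bar\xi|$ is comparable to $|\xi|$. Hence $\lambda I\preceq\nabla^2f\preceq\lambda^{-1}I$ for some $\lambda=\lambda(d,\Lambda)>0$.

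A vertex $v$ of the class corresponds to the point $x_v=L(v_1,\ldots,v_D)/v_d\in[-L,L]^D$. The inverse map $x\mapsto(x/L,1)/\|(x/L,1)\|_P$ is $C\delta$-Lipschitz. By Assumption \ref{a:poly}(ii), every unit cube therefore contains at most $C\delta^{-\gamma}\leq M$ of the points $x_v$.

We make these points central by randomly shifting the grid, as in Arora (1998). Choose $s$ uniformly in $[0,L)^D$, and consider the cubes $s'+[0,L)^D$ with $s'\in s+L\Z^D$. At most $3^D$ of them meet $[-L,L]^D$, and those lie in $[-2L,2L]^D$. The position of $x_v$ within its cube is uniform. It fails to be central with probability at most $DJ(2\theta+2/M)\leq1/2$. There are at most $C\delta^{-d-\gamma}$ vertices, so some collection of $C\log(1/\delta)$ shifts makes every $x_v$ central at least once.

For each resulting cube $s'+[0,L)^D$, apply Theorem \ref{t:local} to $f(s'+\cdot)$, to $g(s'+\cdot)$, and to the central points among the $x_v-s'$. Map the cone $Q$ linearly by
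$$
(\mu,x,t)\ \mapsto\ \big(((\mu s'+x)/L,\ \mu),\ t/L^2\big).
$$
By part (ii) of that theorem, the image lies in $\widehat P$. By part (i), it contains $(v,1)/v_d$ whenever $x_v-s'$ is central. The total size over all classes and cubes is at most
$$
C\log(1/\delta)\,L^{4D/J+D\kappa}\leq\delta^{-D\kappa-\eta}
$$
for small $\delta$, because $4D/J<\eta$. \hfill$\square$

\section{Proof of Theorem \ref{t:random}}

The two rolling balls give the following bounds. If $x\in\partial K$ has outer unit normal $\nu$, then
\begin{align}
h_K(\nu)-\nu^Tv&\leq\Lambda|v-x|^2/2\qquad\text{for }v\in\partial K,\label{e:in}\\
h_K(\nu)-\nu^Tv&\geq|v-x|^2/(2\Lambda)\qquad\text{for }v\in K.\label{e:out}
\end{align}

\subsection*{The upper bound}

By Theorem \ref{t:main}, it suffices to check that, for each fixed $\gamma>0$, Assumption \ref{a:poly} holds with probability tending to one.

In Example \ref{x:bd}, a ball of small radius $s$ centered on $\partial K$ has probability comparable to $s^D$. Take a union bound over a net of $\partial K$. With probability tending to one, every boundary point is within $C(\log n/n)^{1/D}$ of a sample point. By Chernoff's bound, also every ball of radius $\delta$ contains at most $C\log n$ sample points. Together with (\ref{e:in}), this gives both parts of the assumption.

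In Example \ref{x:in} we have $N=\delta^{-(d+1)}$. Put $\epsilon_0=\delta^2\log N$. Each cap $\{v\in K:\nu^Tv\geq h_K(\nu)-\epsilon_0\}$ contains a cap of the same depth of a ball of radius $1/\Lambda$. Its probability is therefore at least a constant times $(\log N)^{(d+1)/2}/N$. Since $(d+1)/2>1$, a union bound over an $\epsilon_0$-net of directions gives $d_H(P,K)\leq C\epsilon_0$ with probability tending to one.

On this event, every vertex lies within $C\epsilon_0$ of $\partial K$. The part of this layer inside a ball of radius $2\delta$ has volume at most $C\delta^D\epsilon_0=C\log N/N$. Chernoff's bound and a union bound over a $\delta$-net show that every ball of radius $\delta$ contains at most $C\log N$ vertices, with probability tending to one.

\subsection*{The lower bounds}

We use the argument of Gouveia et al.\ (2015). Let $H=m(m+1)/2$ for a semidefinite lift of size $m$, and $H=m$ for a linear one. The lift is specified by at most $(H+1)(H+d)$ real numbers, namely a point and a basis of $\mathcal L$ together with their images under $\pi$. The set of vertices of $P$ is finite and is defined by a first-order formula in these numbers. By the Tarski--Seidenberg theorem, its coordinates are algebraic over the field that the numbers generate. Hence the coordinates of the vertices have transcendence degree at most $(H+1)(H+d)$ over $\mathbb Q$.

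In both examples, the ratios $v_1/v_d$ of the sample points are independent and have no atoms. They are therefore algebraically independent almost surely.

In Example \ref{x:bd}, all $n$ sample points are vertices. In Example \ref{x:in}, the bound $d_H(P,K)\leq C\epsilon_0$ and (\ref{e:out}) show that every boundary point is within $C\sqrt{\epsilon_0}$ of a vertex. So there are at least $\epsilon_0^{-D/2}/C=n^{1-o(1)}$ vertices. In both cases $H\geq n^{1/2-o(1)}$, which proves the two lower bounds. \hfill$\square$

\section{Proof of Theorem \ref{t:approx}}

\subsection*{The upper bound}

Take $P$ as in Example \ref{x:net}, with $\delta=(2\epsilon/\Lambda)^{1/2}$. By (\ref{e:in}), $d_H(P,K)\leq\Lambda\delta^2/2=\epsilon$. Every ball of radius $\delta$ contains at most $3^d$ points of the net. So Assumption \ref{a:poly} holds for each fixed $\gamma>0$ once $\epsilon$ is small. Theorem \ref{t:main} applies uniformly over $\mathcal K$, and $D\kappa/2=\max\{(d-1)/8,(d-5)/6\}$.

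\subsection*{The lower bounds}

The next lemma is a form of the rounding argument of Rothvo\ss{} (2013) and Bri\"et et al.\ (2015). We define $H$ as in the previous section.

\begin{lem}\label{l:count}
Let $m\geq2$ and $0<\epsilon<1/2$. Let $\mathcal F$ be a family of convex bodies lying between $\frac12\mathbb B$ and $2\mathbb B$, at pairwise Hausdorff distances greater than $\epsilon$. If each has a semidefinite (respectively, linear) lift of size at most $m$, then $\log|\mathcal F|\leq C_dH^2\log(m/\epsilon)$.
\end{lem}

\begin{proof}
We use the factorization theorem of Gouveia, Parrilo and Thomas (2013, Section 2). If a convex body $K$ with the origin in its interior has a lift of size $m$, then there are matrices $A(x),Z(y)\in\mathcal S^m_+$ with
$$
1-x^Ty=\ip{A(x)}{Z(y)}
$$
for all extreme points $x$ of $K$ and $y$ of its polar $K^\circ$. For a linear lift the matrices can be taken diagonal, and the operations below keep them diagonal. For $K\in\mathcal F$, the left side lies in $[0,5]$.

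If either family of matrices has a common kernel, compress both families to its orthogonal complement, and repeat if necessary. We may thus assume that the convex hull of each family contains a positive definite matrix. The $A(x)$ are then bounded. Let $A_0$ maximize the determinant over their closed convex hull. Replace $A$ by $A_0^{-1/2}AA_0^{-1/2}$ and $Z$ by $A_0^{1/2}ZA_0^{1/2}$, so that $A_0=I$. The first-order condition gives $\tr A(x)\leq m$. Also $\tr Z(y)=\ip{A_0}{Z(y)}\leq5$. Pad the matrices with zeros to restore the order $m$.

The vectors $\zeta(y)=(1,y,Z(y))$ lie in a ball of radius $6$ in a Euclidean space of dimension $k=1+d+H$. Among them, choose a basis of their span whose volume is at least half the supremum. By Cramer's rule, every $\zeta(y)$ is a combination of the basis vectors with coefficients at most $2$ in absolute value. Repeating vectors if necessary, list the basis as $\zeta_1,\ldots,\zeta_k$. Record the cell containing each $\zeta_i$ in a fixed cubic grid whose cells have diameter $\epsilon'=\epsilon/\{4k(m+3)\}$. The logarithm of the number of possible records is at most $C_dH^2\log(m/\epsilon)$.

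Suppose $K$ and $K'$ have the same record, and let $x$ be an extreme point of $K$. The linear functional $(s,y,Z)\mapsto s-x^Ty-\ip{A(x)}{Z}$ has norm at most $m+3$ and vanishes at each $\zeta_i$. Its absolute value at each $\zeta_i'$ is therefore at most $(m+3)\epsilon'$. Consequently, for each extreme point $y$ of $(K')^\circ$,
$$
1-x^Ty\geq\ip{A(x)}{Z'(y)}-2k(m+3)\epsilon'\geq-\epsilon/2.
$$
Thus $K\subset(1+\epsilon/2)K'$. By symmetry $d_H(K,K')\leq\epsilon$, so $K=K'$.
\end{proof}

Let $\phi$ be a smooth function on $\R^d$, supported in $\mathbb B$, with $0\leq\phi\leq\phi(0)=1$. Put $s=A\sqrt\epsilon$, where $A$ is a large constant. Choose $2s$-separated unit vectors $\nu_1,\ldots,\nu_{n_0}$, with $n_0\geq s^{-D}/C$. For $b\in\{0,1\}^{n_0}$, define on the unit sphere
$$
h_b(\nu)=1+5\epsilon\sum_ib_i\,\phi\big((\nu-\nu_i)/s\big).
$$
For small $\epsilon$, the $C^2$ norm of $h_b-1$ is at most $C/A^2$. If $A$ is large enough, $h_b$ is the support function of a smooth body with all radii of curvature in $[1/2,2]$. This body belongs to $\mathcal K$.

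These $2^{n_0}$ bodies are at pairwise distances at least $5\epsilon$. Their $\epsilon$-approximants are at pairwise distances at least $3\epsilon$, and they lie between $\frac12\mathbb B$ and $2\mathbb B$. Apply Lemma \ref{l:count} with $m=m_{\rm sdp}(\epsilon)$ or $m=m_{\rm lp}(\epsilon)$ to obtain
$$
\epsilon^{-D/2}\leq CH^2\log(m/\epsilon).
$$
If $m>\epsilon^{-D}$ there is nothing to prove. Otherwise $\log(m/\epsilon)\leq d\log(1/\epsilon)$. The two lower bounds follow, since $H\leq m^2$ in the semidefinite case and $H=m$ in the linear case. \hfill$\square$

\section*{References}
\begingroup
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

Ambainis, A., Nayak, A., Ta-Shma, A. and Vazirani, U. (2002). Dense quantum coding and quantum finite automata. \textit{J. ACM} 49.

Arora, S. (1998). Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. \textit{J. ACM} 45.

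Barvinok, A. (2012). Approximations of convex bodies by polytopes and by projections of spectrahedra. arXiv:1204.0471.

Barvinok, A. and Veomett, E. (2008). The computational complexity of convex bodies. \textit{Contemp. Math.} 453.

Ben-Tal, A. and Nemirovski, A. (2001). On polyhedral approximations of the second-order cone. \textit{Math. Oper. Res.} 26.

Black, A.\,E., Hertrich, C., Kober, S. and Loho, G. (2026). Two linear programs are better than one. arXiv:2610.15909.

Bri\"et, J., Dadush, D. and Pokutta, S. (2015). On the existence of 0/1 polytopes with high semidefinite extension complexity. \textit{Math. Program.} 153.

Bronshteyn, E.\,M. and Ivanov, L.\,D. (1975). The approximation of convex sets by polyhedra. \textit{Siberian Math. J.} 16.

Dudley, R.\,M. (1974). Metric entropy of some classes of sets with differentiable boundaries. \textit{J. Approx. Theory} 10.

Fawzi, H., Gouveia, J., Parrilo, P.\,A., Robinson, R.\,Z. and Thomas, R.\,R. (2015). Positive semidefinite rank. \textit{Math. Program.} 153.

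Fawzi, H., Saunderson, J. and Parrilo, P.\,A. (2016). Sparse sums of squares on finite abelian groups and improved semidefinite lifts. \textit{Math. Program.} 160.

Fiorini, S., Rothvo\ss, T. and Tiwary, H.\,R. (2012). Extended formulations for polygons. \textit{Discrete Comput. Geom.} 48.

Gouveia, J., Parrilo, P.\,A. and Thomas, R.\,R. (2013). Lifts of convex sets and cone factorizations. \textit{Math. Oper. Res.} 38.

Gouveia, J., Robinson, R.\,Z. and Thomas, R.\,R. (2015). Worst-case results for positive semidefinite rank. \textit{Math. Program.} 153.

Kwan, M., Sauermann, L. and Zhao, Y. (2022). Extension complexity of low-dimensional polytopes. \textit{Trans. Amer. Math. Soc.} 375.

Lupanov, O.\,B. (1958). A method of circuit synthesis. \textit{Izv. VUZ Radiofizika} 1.

Padrol, A. (2016). Extension complexity of polytopes with few vertices or facets. \textit{SIAM J. Discrete Math.} 30.

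Rothvo\ss, T. (2013). Some 0/1 polytopes need exponential size extended formulations. \textit{Math. Program.} 142.

Schneider, R. (2014). \textit{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed. Cambridge University Press.

Shitov, Y. (2014). Sublinear extensions of polygons. arXiv:1412.0728.

Soh, Y.\,S. and Chandrasekaran, V. (2021). Fitting tractable convex sets to support function evaluations. \textit{Discrete Comput. Geom.} 66.

Tropp, J.\,A. (2012). User-friendly tail bounds for sums of random matrices. \textit{Found. Comput. Math.} 12.

Yannakakis, M. (1991). Expressing combinatorial optimization problems by linear programs. \textit{J. Comput. System Sci.} 43.

\endgroup
\end{document}
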